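\documentclass[11pt,a4paper]{amsart}

\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{lemm}{Lemma}[section]
\newtheorem{theo}[lemm]{Theorem}
\newtheorem{prop}[lemm]{Proposition}
\newtheorem{coro}[lemm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[lemm]{Definition}
\theoremstyle{remark}
\newtheorem{exam}[lemm]{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Hi}{\mathcal{H}}
\newcommand{\Fl}{\mathcal{F}}
\newcommand{\Co}{\mathcal{C}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\dd}{\mathsf{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\SL}{\mathsf{SL}}
\newcommand{\GL}{\mathsf{GL}}
\newcommand{\Sym}{\mathsf{Sym}}
\newcommand{\val}{\mathsf{val}}
\newcommand{\dist}{\mathsf{dist}}
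\newcommand{\dev}{\mathsf{dev}}
\newcommand{\red}{\mathrm{red}}
\newcommand{\reg}{\mathrm{reg}}

\begin{document}
\title[Tangent Cones of the Hitchin Base]{Tangent Cones of the Hitchin Base at Singular Spectral Curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the tangent cone of the special K\"ahler metric at every point of the $\GL(n,\C)$- and $\SL(n,\C)$-Hitchin base. The spectral curve may have arbitrary singularities and may be reducible or non-reduced. The tangent cone is unique. It is an explicit product of Argyres--Douglas cones, parabolic Hitchin bases and flat orbifolds, read off from the Puiseux expansions of the curve. For a reduced spectral curve, the Euclidean factor has the dimension of the semi-abelian quotient of the Jacobian. The same description holds for linear systems on K3 surfaces at all curves without multiple rational components. These linear systems are collapsed limits of compact hyperk\"ahler manifolds.
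\end{abstract}

\maketitle

\section{Introduction}
The Hitchin system \cite{Hi87} fibres the moduli space of Higgs bundles on a compact Riemann surface over a vector space $B$. Its regular fibres are Jacobians of spectral curves, and their periods define a special K\"ahler metric on the regular locus of $B$ \cite{Fr99}. Over this locus, the special K\"ahler metric governs the geometry of the moduli space at infinity \cite{MSWW,Fr20}. It is incomplete, and its singularities record how the fibres degenerate.

In physics, $B$ is the Coulomb branch of a four-dimensional field theory, and the scaling limit of $B$ at a singular point describes the theory at low energies. For quasi-homogeneous singularities of the spectral curve, dimensional analysis predicts the limit and leads to the Argyres--Douglas theories \cite{AD95,Xie13}. Gaiotto, Seiberg and Tachikawa \cite{GST} found gauge theories for which a single scaling is not enough. There the limit consists of two such theories, living at different scales and joined by an infrared free gauge field.

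Mathematically, more is known about the singular fibres than about the base near them. Horn \cite{Ho22} described the $\SL(2,\C)$-fibres with integral spectral curve by semi-abelian spectral data. These consist of a point of a Prym variety together with Hecke parameters in $(\C^*)^{r_1}\times\C^{r_2}$. The abelian part gives the subintegrable systems of Hitchin \cite{Hi19,Hi21}, which describe the geometry along the strata of the singular locus (see also \cite{HHL}). In the transverse directions, isolated singularities in complex dimension one were studied in \cite{Ha15,CH17}, and upper bounds for the metric in any dimension were proved in \cite{TZ20}. The results closest to ours concern $\SL(2,\C)$. Huang, Wang and Xu \cite{HWX} found the asymptotics of the metric at nodal spectral curves. Wang and Xu \cite{WX} described it, up to bounded factors, near a quadratic differential with a quadruple zero in genus two.

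Here we compute the scaling limit at all points of $B$ and in all ranks.\\

Let $X$ be a compact Riemann surface of genus $g\geq 2$ and let
\[ B=\bigoplus_{k=1}^n H^0(X,K_X^k).\]
The special K\"ahler distance extends to a distance $\dd$ on all of $B$ (Corollary \ref{coro:extend}). Fix $o\in B$ and let $\Sigma=\sum m_i\Sigma_i\subset T^*X$ be its spectral curve. At each singular point of $\Sigma_\red$, the Puiseux roots of $\Sigma$ form a tree of clusters according to their orders of contact. Attaching the ends of these trees to the components $\Sigma_i$ gives a graph $\Gamma$. Each edge of $\Gamma$ carries a positive integer $\kappa$ (Section \ref{ssec:clusters}).

\begin{theo}[Thm.~\ref{theo:main}]\label{theo:intro}
For every $o\in B$, the spaces $(B,\eps^{-1}\dd,o)$ converge in the pointed Gromov--Hausdorff sense, as $\eps\to0$, to the metric product
\[ \Co=\C^{b_1(\Gamma)}\times\prod_{\text{edges}}\left(\C^{\kappa-1}/\mathfrak S_{\kappa}\right)\times\prod_{c}\A_c\times\prod_i\Hi_i .\]
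Here $c$ runs through the vertices of the trees and $\A_c$ is an explicit special K\"ahler cone of Argyres--Douglas type. The cone $\Hi_i$ is a parabolic Hitchin base of rank $m_i$ on the normalisation of $\Sigma_i$. At a singular point with exactly two tangent lines, the two edges leaving the root of the tree are counted once.
\end{theo}

The factors are defined in Section \ref{ssec:factors}. As a variety, $\Co$ is an affine space with coordinates of positive rational weights $\Delta_1,\dots,\Delta_N$, and its volume ratio is $(\Delta_1\cdots\Delta_N)^{-1}$. We construct holomorphic coordinates on $B$ in which the convergence is realised by diagonal dilations. The $l$-th coordinate is scaled by $\eps^{\Delta_l}$, except on the first two factors, where $\eps$ has to be replaced by $\eps/\sqrt{\log(1/\eps)}$. These two factors are the counterpart of the free gauge field in \cite{GST}.

For reduced curves, the tangent cone separates the additive part of the spectral data from the rest.

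\begin{coro}[Cor.~\ref{coro:reduced}]
Let $\Sigma$ be reduced, so that its Jacobian is an extension of an abelian variety of dimension $r_0$ by $(\C^*)^{r_1}\times\C^{r_2}$. Then the tangent cone is the product of $\C^{r_0+r_1}$ and a cone of complex dimension $r_2$ without Euclidean factor. In particular, it is Euclidean if and only if $\Sigma$ has at worst nodes.
\end{coro}

For $\SL(n,\C)$ one removes a factor $\C^g$. In rank two this gives a complete list.

\begin{coro}[Cor.~\ref{coro:sl2}]
Let $q\in H^0(X,K_X^2)$ be non-zero. The tangent cone of the $\SL(2,\C)$-Hitchin base at $q$ is the product of a Euclidean space and, for each zero of order $\nu\geq3$, the cone of curves
\[ y^2=x^\nu+\sum_{0\leq i<\nu/2-1}u_ix^i .\]
\end{coro}

The proof uses only that $T^*X$ is a holomorphic symplectic surface. Hence Theorem \ref{theo:intro} also holds for a linear system of curves of genus at least two on a K3 surface, at every curve without multiple rational components. By \cite{GTZ,TZ20}, this linear system with its special K\"ahler distance is the limit of the Ricci-flat metrics on a Beauville--Mukai system as the fibres shrink. So we obtain the tangent cones of these collapsed limits at all such points. We do not treat structure groups of other types, nor the metric on the total space.

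Two ideas drive the proof. First, the Laurent coefficients of the power sums of each cluster are holomorphic functions on $B$ with exact scaling behaviour, and a suitable selection of them is a coordinate system. Secondly, the metric is the $L^2$-metric on the roots of a polynomial. This reduces Gromov--Hausdorff convergence to convergence of roots, so that no analysis of the discriminant near $o$ is needed. The tree of clusters goes back to Kuo and Lu \cite{KL77}, and we use the terminology of \cite{DDMM}. The passage from H\"older potentials to H\"older distances is due to Li \cite{Li21}. Realising tangent cones by weighted dilations is familiar from \cite{DS17}. For a multiple of a smooth curve on a K3 surface, the underlying algebraic degeneration is that of \cite{DEL}.\\

\noindent\textbf{Structure}\quad Section \ref{sec:prel} fixes the setting and introduces clusters. In Section \ref{sec:L2}, we prove a convergence criterion for metrics defined by roots of polynomials. We define the model cone and compute its dimension in Section \ref{sec:model}, and construct the coordinates in Section \ref{sec:coord}. Section \ref{sec:limits} describes the limits of the curves at all scales. In Section \ref{sec:cones}, we prove the main theorem and its corollaries and work out examples.

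\section{Preliminaries}\label{sec:prel}
\subsection{Curves on symplectic surfaces}
Let $S$ be a complex surface with a holomorphic symplectic form $\Omega$. Let $(\Sigma_b)_{b\in B}$ be a holomorphic family of compact effective divisors on $S$, over a connected complex manifold $B$ of dimension $N\geq2$. We write $f_b$ for local equations, and a dot for the derivative along $\dot b\in T_bB$. We assume throughout that
\begin{itemize}
\item[i)] for all $b$ and all $\dot b\neq0$, the function $\dot f/f$ has a pole somewhere on $\Sigma_b$;
\item[ii)] the locus $B^\reg$ of smooth curves is non-empty, and these curves are connected of genus $N$.
\end{itemize}
This holds for the spectral curves in $T^*X$, with $N=n^2(g-1)+1$. It also holds for the complete linear system of a smooth curve of genus $N$ on a K3 surface. All $\Sigma_b$ are connected, and $\Sigma_b^2=2N-2$ by adjunction.

For $b\in B^\reg$, let $\alpha=\mathsf{Res}(\dot f\Omega/f)\in H^0(K_{\Sigma_b})$. The special K\"ahler metric \cite{Hi99} is $|\dot b|^2=\frac i2\int\alpha\wedge\bar\alpha$. We denote its distance by $\dd$. Suppose that $\Omega=dy\wedge dx$ and $f_b=\prod(y-y_i(b;x))$. Then $\alpha=\pm\dot y_i\,dx$, so this chart contributes
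\begin{equation}\label{equ:area}
\int\sum_i|\dot y_i|^2\,|dx|^2
\end{equation}
to $|\dot b|^2$ (cf.\ \cite{MSWW,Hi21}).

From now on we fix $o\in B$ and write $\Sigma=\Sigma_o=\sum m_i\Sigma_i$. Let $\tilde\Sigma_i$ be the normalisation of $\Sigma_i$ and $g_i$ its genus. We assume that
\begin{equation}\label{equ:hyp}
g_i\geq1\quad\text{whenever}\quad m_i\geq2 .
\end{equation}
This is automatic for spectral curves, because $\tilde\Sigma_i$ covers $X$.

\subsection{Clusters}\label{ssec:clusters}
Let $p$ be a singular point of $\Sigma_\red$. Choose coordinates centred at $p$ with $\Omega=dy\wedge dx$, such that $\{x=0\}$ is tangent to no branch. Take for $f_b$ a Weierstrass polynomial in $y$, of degree $n_p$. Put $\eta=xy$ and
\[ G_b(x,\eta)=x^{n_p}f_b(x,\eta/x).\]
The roots $\eta_1,\dots,\eta_{n_p}$ of $G_o$, listed with multiplicity, are Puiseux series of valuation at least $2$.

A \emph{cluster} is a multiset of the form $c=\{\eta_l\mid\val(\eta_l-\eta_i)\geq r\}$, for some $i$ and some $r\leq\infty$. Let $m_c$ be its size, $\varphi_c$ the mean of its elements, and
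\[ r_c=\min_{\eta_i,\eta_l\in c}\val(\eta_i-\eta_l)\in[2,\infty].\]
Clusters form a tree under inclusion. The \emph{root cluster} consists of all $\eta_i$. The \emph{leaves} are the clusters with $r_c=\infty$, and the other clusters are called \emph{inner}. If $c$ is not the root cluster, we write $r_c^-$ for the value of $r$ at its parent.

The monodromy around $x=0$ permutes the clusters. Let $e_c$ be the length of the orbit of $c$, so that $\varphi_c\in\C\{x^{1/e_c}\}$. Orbits of leaves correspond to branches, that is, to points $z$ of the curves $\tilde\Sigma_i$. For any $\eta_i\in c$, put
\[ I_c=\sum_{\eta_l\notin c}\left(\val(\eta_i-\eta_l)-1\right),\qquad J_c=I_c+n_p-m_c,\qquad\kappa_c=\min(m_c,I_c).\]
If $e_c=1$, then $I_c$ is an integer. If $e_c>1$, a conjugate cluster contributes at least $m_c$ to $I_c$, so $\kappa_c=m_c$. Only the root cluster has $\kappa_c=0$.

For a child $c'$ of $c$ we have
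\[ \varphi_{c'}-\varphi_c=\theta_{c'}x^{r_c}+\text{higher terms},\qquad I_{c'}=I_c+(r_c-1)(m_c-m_{c'}),\]
with pairwise distinct $\theta_{c'}\in\C$. Write $e_cr_c=a/d$ in lowest terms. The stabiliser of $c$ multiplies the $\theta_{c'}$ by the $d$-th roots of unity. Hence $e_{c'}=de_c$ if $\theta_{c'}\neq0$, and $e_{c'}=e_c$ otherwise.

In the variable $h=\eta-\varphi_c$, we factor
\begin{equation}\label{equ:factor}
G_o=\gamma_cx^{J_c}P_c(x,h)V_c(x,h),\qquad P_c=\prod_{\eta_i\in c}(h+\varphi_c-\eta_i).
\end{equation}
Here $\gamma_c\in\C^*$, and $V_c$ is the product of the factors $h+\varphi_c-\eta_l$ for $\eta_l\notin c$, each divided by the leading term of $\varphi_c-\eta_l$.

\begin{lemm}\label{lemm:holo}
Let $e_c=1$. If $x^{J_c+j}h^{m_c-k}$ occurs in $G_b(x,\varphi_c+h)$ or in $\dot G(x,\varphi_c+h)$, then $j\geq k-I_c$.
\end{lemm}
\begin{proof}
The series $\varphi_c/x$ is holomorphic. So $f_b$ and $\dot f$ are power series in $x$ and $h/x$.
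\end{proof}

\begin{defi}
The vertices of the graph $\Gamma$ are the components $\Sigma_i$ and the orbits of inner clusters at all singular points. Its edges are the orbits of non-root clusters $c$. The edge $c$ runs from the parent of $c$ to $c$ if $c$ is inner, and to the component containing the branch if $c$ is a leaf. If a root cluster has $r_c=2$ and exactly two children, we call the two edges leaving it \emph{paired}.
\end{defi}

The graph is connected. Paired edges occur at the points with exactly two tangent lines. If $c,c'$ are paired, then $\kappa_c=\kappa_{c'}=\min(m_c,m_{c'})$. We tacitly choose one cluster in each orbit.

\section{Metrics Defined by Roots of Polynomials}\label{sec:L2}
We equip $\Sym^m\C=\C^m/\mathfrak S_m$ with the Euclidean norm $|\cdot|$ and the quotient distance $\dist$. We will often use that, on bounded sets, a point of $\Sym^m\C$ is a $\frac1m$-H\"older function of its first $m$ power sums, and also of its elementary symmetric functions $\sigma_1,\dots,\sigma_m$.

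\begin{defi}
An \emph{$L^2$-family} on a ball $D\subset\C^N$ consists of a $\sigma$-finite measure space $Y$ and a measurable map $(U,y)\mapsto\Phi(U,y)\in\Sym^{m(y)}\C$, where $m(y)\leq m$. We require that $\Phi$ is holomorphic in $U\in D$ and that $\|\Phi\|^2=\int_Y\sup_U|\Phi(U,y)|^2<\infty$. We put
\[ \psi(U)=\int_Y|\Phi(U)|^2,\quad\rho(U,U')^2=\int_Y\dist(\Phi(U),\Phi(U'))^2,\quad|\xi|_\Phi^2=\int_Y|\partial_\xi\Phi|^2 .\]
The last expression is defined for a tangent vector $\xi$ to a complex submanifold at $U$, provided that for almost every $y$ the entries of $\Phi(\cdot,y)$ are holomorphic on the submanifold near $U$.
\end{defi}

Let $Z\subsetneq D$ be an analytic subset. A continuous Hermitian metric $\g$ on $D\setminus Z$ is \emph{$\lambda$-comparable} to $\Phi$ if $|\cdot|_\Phi$ is defined on $D\setminus Z$ and $\lambda^{-1}|\xi|_\Phi\leq|\xi|_\g\leq\lambda|\xi|_\Phi$.

\begin{lemm}\label{lemm:holder}
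Let $\Phi$ be an $L^2$-family. On a compact subset of $D$, the following hold with constants depending only on this subset, $m$ and $\|\Phi\|$.
\begin{itemize}
\item[i)] The functions $\rho$ and $\psi$ are $\frac1m$-H\"older.
\item[ii)] For every holomorphic disc $u$, the distributional Laplacian of $\psi\circ u$ is $4|u'|_\Phi^2$.
\item[iii)] If $\g$ is $\lambda$-comparable to $\Phi$, its distance satisfies
\[ \lambda^{-1}\rho(U,U')\leq\dd_\g(U,U')\leq C\lambda|U-U'|^{1/2m}.\]
In particular, $\dd_\g$ extends continuously to $D\times D$.
\end{itemize}
\end{lemm}
\begin{proof}
For i), divide $\Phi(\cdot,y)$ by its supremum, apply the Cauchy estimates to the power sums and integrate over $Y$. Note that $\sqrt\psi$ is $1$-Lipschitz for $\rho$.

For ii), the entries of $\Phi(u(z),y)$ are locally Puiseux series in $z$. So $|\Phi(u(z),y)|^2$ is continuous, and outside a discrete set it is smooth with Laplacian $4|\partial_z\Phi|^2$. It is therefore subharmonic, and its Laplacian has no atoms. Integrate over $Y$.

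The lower bound in iii) is Minkowski's inequality along polygonal paths. For the upper bound, let $U,U'\notin Z$ be at a small distance $t$, and let $u$ parametrise the complex line through them. This line meets $Z$ in a discrete set. By i) and ii), the integral of $|u'|_\Phi^2$ over a disc of radius $\tau$ is at most $C\tau^{1/m}$. Join $U$ to $U'$ by two segments through a point $w$ of the line, and average over $w$ in the disc of radius $t$ about the midpoint. The mean length is at most
\[ C\lambda\int_{|w-U|<2t}|u'|_\Phi\left(\frac1{|w-U|}+\frac1{|w-U'|}\right)|dw|^2 .\]
By Cauchy--Schwarz on dyadic annuli, this is at most $C\lambda t^{1/2m}$.
\end{proof}

\begin{coro}\label{coro:extend}
The distance $\dd$ extends to a distance on $B$ which induces the usual topology.
\end{coro}
\begin{proof}
Cover a given curve $\Sigma_b$ by finitely many Darboux charts with Weierstrass equations. Their roots form an $L^2$-family, which is comparable to the metric by \eqref{equ:area}. So $\dd$ extends continuously. Since $\dot f=-\sum_i\dot y_i\prod_{l\neq i}(y-y_l)$, the $L^2$-norm of the coefficients of $\dot f$ is at most $C|\dot b|$. By assumption i), this norm is a Hermitian metric on a neighbourhood of $b$. Hence $\dd$ locally dominates a Riemannian distance.
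\end{proof}

We have to rule out that limits of such distances acquire short cuts along the discriminant. The following condition does this.

\begin{defi}
An $L^2$-family is \emph{tame} if $\rho$ separates points and there are closed algebraic sets $\C^N=Z_0\supsetneq Z_1\supset\dots\supset Z_s=\varnothing$, such that each $(Z_k\setminus Z_{k+1})\cap D$ is smooth and $|\cdot|_\Phi$ is a continuous Hermitian metric on it.
\end{defi}

\begin{prop}\label{prop:criterion}
Let $\Phi$ be tame and let $\dd_\Phi$ be the distance of the metric $|\cdot|_\Phi$ on $D\setminus Z_1$. Let $\Phi_\eps$ be $L^2$-families on $D$ with uniformly bounded $m$ and $\|\Phi_\eps\|$, such that $\psi_\eps\to\psi$ and $\rho_\eps\to\rho$ pointwise. Let $\g_\eps$ be metrics on $D\setminus Z^\eps$ which are $(1+o(1))$-comparable to $\Phi_\eps$. Then
\begin{itemize}
\item[i)] $\limsup\dd_{\g_\eps}\leq\dd_\Phi$, locally uniformly;
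\item[ii)] if paths $\gamma_\eps$ in $D\setminus Z^\eps$ stay in a compact subset of $D$ and their endpoints converge to $U,U'$, then the lower limit of their $\g_\eps$-lengths is at least $\dd_\Phi(U,U')$.
\end{itemize}
\end{prop}
\begin{proof}
Let $\ell$ be the length distance of $\rho$, defined with all paths in $D$. We prove both statements with $\ell$ in place of $\dd_\Phi$. This suffices, because $\ell\leq\dd_\Phi$ by Lemma \ref{lemm:holder}, and i) for the constant sequence gives the reverse inequality.

By Lemma \ref{lemm:holder}, $\psi_\eps$ and $\rho_\eps$ converge locally uniformly. For ii), assume that the lengths converge to $T<\infty$, and parametrise the paths by $[0,1]$ with constant speed. Then $\rho(\gamma_\eps(t),\gamma_\eps(t'))\leq T|t-t'|+o(1)$ uniformly. So a subsequence converges to a path of $\rho$-length at most $T$.

For i), the $\dd_{\g_\eps}$ are equicontinuous. Let $\dd'$ be the limit of a subsequence. We claim that for $U\in Z_k\setminus Z_{k+1}$,
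\begin{equation}\label{equ:tangential}
\dd'(U,U')\leq(1+o(1))\,\rho(U,U')\qquad\text{as }U'\to U\text{ in }Z_k .
\end{equation}
Let $\iota$ be a local parametrisation of $Z_k$ by $T_UZ_k$ with $d\iota_0=\mathrm{id}$. Write $U'=\iota(\tau\xi)$ with $|\xi|_\Phi=1$ and $\tau>0$. On the disc $u(z)=\iota(z\xi)$, $|z|<2\tau$, we have $|u'|_\Phi=1+o(1)$ as $\tau\to0$.

Translate $u$ by vectors tending to $0$, so as to obtain discs $u_\eps$ not contained in $Z^\eps$. By Lemma \ref{lemm:holder} ii), the measures $|u_\eps'|^2_{\Phi_\eps}|dz|^2$ converge weakly to $|u'|^2_\Phi|dz|^2$. Consider the horizontal segments of a thin rectangle $[0,\tau]\times[0,\tau']$. Almost all of them miss $u_\eps^{-1}(Z^\eps)$. By Cauchy--Schwarz, the upper limit of their mean $\g_\eps$-length is at most $\tau\sup|u'|_\Phi$. Letting $\eps\to0$ and then $\tau'\to0$, we get $\dd'(U,U')\leq(1+o(1))\tau$. On the other hand, Fatou's lemma gives $\rho(U,U')\geq(1-o(1))\tau$. This proves \eqref{equ:tangential}.

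Now let $\gamma:[0,T]\to D\setminus Z_{k+1}$ be $1$-Lipschitz for $\rho$. We show by induction on $k$ that $\dd'(\gamma(0),\gamma(T))\leq T$. It is enough to prove that the continuous function $t\mapsto\dd'(\gamma(0),\gamma(t))$ has upper right derivative at most $1$ everywhere. If $\gamma(t)\notin Z_k$, this follows from the induction hypothesis. Otherwise, for $t'>t$ let $t''$ be the last time in $[t,t']$ at which $\gamma$ lies in $Z_k$. By induction and continuity, $\dd'(\gamma(t''),\gamma(t'))\leq t'-t''$. By \eqref{equ:tangential}, $\dd'(\gamma(t),\gamma(t''))\leq(1+o(1))(t''-t)$. Adding these completes the induction, and hence $\dd'\leq\ell$.
\end{proof}

\section{The Model Cone}\label{sec:model}
\subsection{The factors}\label{ssec:factors}
\begin{defi}\label{defi:AD}
Let $c$ be an inner cluster, $m=m_c$, $r=r_c$, and put $Q_c=\prod_{c'}(h-\theta_{c'}x^r)^{m_{c'}}$, where $c'$ runs through all children of $c$. Then $\A_c$ is the affine space of polynomials $Q=Q_c+\dot Q$ in $x^{1/e_c}$ and $h$, with
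\[ \dot Q=\sum_{k=1}^m\sum_ju_{jk}\,x^jh^{m-k},\]
such that
\begin{itemize}
\item[a)] $u_{jk}=0$ unless $j>0$ and $j\geq k-\kappa_c$;
\item[b)] for each child $c'$, all exponents of $x$ in $\dot Q(x,\theta_{c'}x^r+h)$ are smaller than $r(m-m_{c'})$.
\end{itemize}
Its origin is $Q_c$, and $u_{jk}$ has weight $k-j/r$. The metric is $\int\sum_i|\dot h_i|^2|dx/x|^2$, where the $h_i$ are the roots of $Q$ and the integral is over $x^{1/e_c}\in\C^*$.
\end{defi}

Condition b) is homogeneous. It says that, as $x\to\infty$, exactly $m_{c'}$ roots have the form $\theta_{c'}x^r+o(1)$.

\begin{defi}
For a component $\Sigma_i$, let
\[ \Hi_i=\bigoplus_{k=1}^{m_i}H^0\Big(\tilde\Sigma_i,K^k\big(\textstyle\sum_z\min(k-1,\kappa_z)\,z\big)\Big),\]
where $z$ runs through the branches of $\Sigma_i$ at singular points of $\Sigma_\red$. The $k$-th summand has weight $k$. A point of $\Hi_i$ defines a spectral curve in $T^*\tilde\Sigma_i$, and the metric is given by \eqref{equ:area}.
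\end{defi}

Near $z$, write covectors as $h\,dx/x$ and the equation of this spectral curve as $h^{m_i}+\sum u_{jk}x^jh^{m_i-k}$. The pole conditions then become condition a) for the leaf $z$.

\begin{defi}
Let $\Fl$ be the space of tuples $(\mu_c)\in\prod_{\text{edges}}\Sym^{\kappa_c}\C$, such that $(e_c\sigma_1(\mu_c))$ is a $1$-cycle on $\Gamma$, and $\mu_{c'}=-\mu_c$ for paired edges. The entries of $\mu_c$ have weight $1$. The metric is $\sum\ell_c|\dot\mu_c|^2$, where $\ell_c=2\pi e_c(1/r_c^--1/r_c)$.
\end{defi}

Splitting each $\mu_c$ into its mean and its trace-free part shows that $\Fl$ is isometric to $\C^{b_1(\Gamma)}\times\prod\C^{\kappa_c-1}/\mathfrak S_{\kappa_c}$, with paired edges counted once. The \emph{model cone} is
\[ \Co=\Fl\times\prod_c\A_c\times\prod_i\Hi_i .\]

\subsection{The dimension}
Put $T_c=\binom{m_c-\kappa_c}2$ and $E_c=\frac12m_c+T_c$. For an inner cluster $c$, let $\pi_c$ be the number of unordered pairs of elements of $c$ which lie in different children. Let $\zeta_c=\kappa_{c'}-1$ if the edges $c'$ leaving $c$ are paired, and $\zeta_c=0$ otherwise.

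\begin{lemm}\label{lemm:count}
All weights of $\A_c$ are greater than $1$, and
\[ \dim\A_c+\sum_{c'}\kappa_{c'}-1-\zeta_c=e_cr_c\pi_c-E_c+\sum_{c'}E_{c'},\]
where the sums run over the edges leaving $c$.
\end{lemm}
\begin{proof}
Write $m=m_c$, $\kappa=\kappa_c$, $t=x^{1/e_c}$, and $w=e_cr_c=a/d$ in lowest terms. Put $a'=a-d\geq d$. If $d=1$, we translate $h$ by a multiple of $t^w$, so that a largest child has $\theta=0$. This preserves condition a). Let $m_0,\kappa_0,T_0$ be the invariants of the child with $\theta=0$, and let them be zero if there is no such child. The other children form orbits of length $d$, with sizes $m_1,\dots,m_s$. Put $M=\sum_{i\geq1}m_i$, so that $m=m_0+dM$. By Section \ref{ssec:clusters}, these other children have $\kappa_{c'}=m_{c'}$, and $\kappa_0=\min(m_0,\kappa+a'M)$.

The monomial $t^jh^{m-k}$ belongs to the weight $\Delta=k-j/w\in\frac1a\Z$. Put $q=\lceil\Delta\rceil-1$. In weight $\Delta$, condition b) says that $\dot Q$ vanishes to order at least $m_{c'}-q$ along $h=\theta_{c'}t^w$. If $\Delta\leq1$, this forces $\dot Q=0$, since $\deg_h\dot Q<m$.

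Let $\Delta>1$. Let $n_\Delta$ be the number of monomials of weight $\Delta$ which satisfy a) and the condition at $\theta=0$. Their span is a fixed monomial times the space of polynomials of degree less than $n_\Delta$ in $h^d/t^a$. The other children impose $v_\Delta=\sum_{i\geq1}\max(m_i-q,0)$ vanishing conditions at distinct non-zero points. So the weight $\Delta$ part has dimension $\max(n_\Delta-v_\Delta,0)$.

\emph{Step 1: comparison of $n_\Delta$ and $v_\Delta$.} Assume $v_\Delta>0$. Then $v_\Delta\leq M-q$. In terms of $\alpha=j-k+\kappa$ and $\beta=m-k$, our monomials are given by
\[ \alpha\geq\max(\kappa-q,0),\quad\beta\geq\max(m_0-q,0),\quad d\alpha+a'\beta=d\kappa+a'm-a\Delta .\]
An integer $l$ has at least $(l+a)/(a'd)-1$ representations as a non-negative integral combination of $d$ and $a'$. Hence
\[ n_\Delta\geq M-1-\frac W{a'd},\qquad W=a(\Delta-1)-d\min(\kappa,q)-a'\min(m_0,q).\]
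So $n_\Delta\geq M-q\geq v_\Delta$ as soon as $W<qa'd$. Note that $\Delta-1\leq q$. If $d\geq2$, then $a<a'd$ and the inequality holds.

If $d=1$, then $m_0>q$, and so $W\leq q-\min(\kappa,q)$. The inequality then holds unless $a'=1$, $\kappa=0$ and $\Delta=q+1$. In that case $c$ is a root cluster with $r_c=2$, and $n_\Delta=M-q-1$. If $s\geq2$, we still have $v_\Delta\leq n_\Delta$. If $s=1$, the edges are paired, and $v_\Delta=n_\Delta+1$ for $\Delta=2,\dots,m_1$. In all cases,
\[ \dim\A_c-\zeta_c=\sum_{\Delta>1}n_\Delta-\sum_{\Delta>1}v_\Delta,\qquad\sum_{\Delta>1}v_\Delta=a\sum_{i\geq1}\binom{m_i}2 .\]

\emph{Step 2: counting monomials.} The sum of the $n_\Delta$ is the number of $(j,k)$ with
\[ k\leq m,\qquad1\leq j<w(k-1),\qquad j<aM,\qquad j\geq k-\kappa .\]
The first two conditions have $\sum_{l=1}^{m-1}(\lceil wl\rceil-1)$ solutions. Of these, $\sum_{l=1}^{m_0-1}\lceil wl\rceil$ violate the third, as one sees by translating by $(aM,dM)$. Further, $T_c$ violate the fourth, and $\binom{m_0-\kappa_0+1}2=T_0+m_0-\kappa_0$ violate both. Moreover,
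\[ \sum_{l=m_0}^{m-1}\lceil wl\rceil=w\left(\binom m2-\binom{m_0}2\right)+\frac{M(d-1)}2 .\]
Altogether,
\[ \dim\A_c-\zeta_c=w\pi_c+\frac{M(d-1)}2-(m-1)-T_c+T_0+m_0-\kappa_0 .\]
Adding $\sum\kappa_{c'}-1=\kappa_0+M-1$ gives $w\pi_c-\frac12M(d-1)-T_c+T_0$. This equals $w\pi_c-E_c+\sum E_{c'}$.
\end{proof}

\begin{prop}\label{prop:dim}
We have $\dim\Co=N$.
\end{prop}
\begin{proof}
For $k\geq2$, the line bundles defining $\Hi_i$ have degree greater than $2g_i-2$. This follows from \eqref{equ:hyp}, because a component with $g_i=1$ contains a singular point of $\Sigma_\red$. Otherwise we would have $\Sigma^2=0$. By Riemann--Roch,
\[ \dim\Hi_i=m_i^2(g_i-1)+1+\sum_z\left(\tfrac12m_z^2-E_z\right).\]
Also $\dim\Fl=\sum_{\text{edges}}\kappa_c-\#\{\text{vertices}\}+1-\sum\zeta_c$. We sum the identity of Lemma \ref{lemm:count} over all inner vertices. Since $E_c=\frac12n_p^2$ for a root cluster, we obtain
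\[ \dim\Co-1=\sum_im_i^2(g_i-1)+\sum_p\Big(\sum\val(\eta_i-\eta_l)-\tfrac12n_p^2+\tfrac12\sum_zm_z^2\Big).\]
The first inner sum runs over the $\frac12(n_p^2-\sum e_zm_z^2)$ unordered pairs with $\eta_i\neq\eta_l$. Recall that $\val(\eta_i-\eta_l)=1+\val(y_i-y_l)$. The sum of $\val(y_i-y_l)$ over the pairs of roots of one reduced branch $z$ is $\delta_z+\frac12(e_z-1)$, where $\delta_z$ is the delta invariant. Over the pairs from two branches, it is the intersection number $z\cdot z'$. So the bracket equals $\sum m_z^2\delta_z+\sum_{z<z'}m_zm_{z'}\,z\cdot z'$. By adjunction on $S$, the right hand side is $\frac12\Sigma^2=N-1$.
\end{proof}

\subsection{The metric}\label{ssec:metric}
On a ball $D\subset\Co$, the metrics above come from an $L^2$-family $\Phi$.
\begin{itemize}
\item For $\A_c$, fix a large number $A$. Over $|x|\leq A$ we take the roots of $Q$. Over $|x|>A$ we take, for each child $c'$, the corresponding group of roots minus $\theta_{c'}x^{r_c}$.
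\item For $\Hi_i$ we take the roots in finitely many charts, weighted by a partition of unity. Near the points $z$ we use the frame $dx/x$.
\item For $\Fl$ we take, for each edge, an atom of mass $\ell_c$ with value $(\mu_c,0,\dots,0)\in\Sym^{m_c}\C$.
\end{itemize}
At each puncture these functions decay like a power of the local coordinate, uniformly on $D$. So $\|\Phi\|<\infty$. For large $A$, optimal matchings of roots respect the groups. Hence $\rho$ does not depend on $D$ or $A$. It separates points and is homogeneous of degree one for the weighted dilations. In particular, $\rho(0,\cdot)$ is proper on $\Co$.

\begin{prop}\label{prop:model}
The family $\Phi$ is tame. Each of $\A_c$ and $\Hi_i$ is a metric cone, and is the completion of a special K\"ahler metric on a dense Zariski open subset. If $\Delta_1,\dots,\Delta_N$ are the weights of $\Co$, its unit ball has $(\Delta_1\cdots\Delta_N)^{-1}$ times the Euclidean volume.
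\end{prop}
\begin{proof}
Let $Z\subset\Co$ be an irreducible subvariety. On a smooth dense open subset of $Z$, the coincidences among the entries of the $\mu_c$ are constant. After shrinking it, the compact normalisations of the reduced curves defined by the other factors form a smooth family, with constant multiplicities and with \'etale divisor of punctures.

The symplectic form pulls back to a holomorphic $2$-form on this family. Indeed, near a puncture it is $d(h-\theta x^r)\wedge dx/x$ for a suitable $\theta$, where $h-\theta x^r$ vanishes along the divisor of punctures. Contracting it with a lift of $\xi\in TZ$ gives a holomorphic $1$-form on the fibre. This form depends holomorphically on $\xi$ and equals $\dot h_i\,dx/x$. So $|\xi|_\Phi^2$ is the sum of a flat term and a Hodge norm weighted by multiplicities. It is continuous, and it is positive because the roots determine the point of $\Co$. Noetherian induction shows that $\Phi$ is tame.

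Take $Z=\Co$. We have just embedded the tangent space of $\A_c$ into the space of holomorphic $1$-forms on the normalised curve. Conversely, let such a form be given by $\alpha_i\,dx/x$ on the $i$-th sheet, and put $\dot Q=-\sum_i\alpha_iQ/(h-h_i)$. The coefficients of $\dot Q$ are traces of holomorphic forms divided by $dx/x$, so they are regular on $\C^*$. The $\alpha_i$ vanish at the punctures, which gives b) and $j>0$. If $e_c=1$, the condition $j\geq k-\kappa_c$ says that the coefficients of $\prod(y-h_i/x)$ have poles of order at most $\kappa_c$. Equivalently, $\prod\max(1,|h_i/x|)=O(|x|^{-\kappa_c})$. The variations of these coefficients are then $o(|x|^{-\kappa_c-1})$, so they satisfy the same pole condition.

Hence the tangent space is the space of all holomorphic $1$-forms. The form $h\,dx/x$ has no residues. Its cohomology class defines a local immersion into $H^1$ with tangent space $H^{1,0}$. This immersion is Lagrangian for the intersection form weighted by multiplicities, so the metric is special K\"ahler \cite{Hi99}. The same argument applies to $\Hi_i$.

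Since $\rho$ is proper, Lemma \ref{lemm:holder} identifies each factor with its completion. The weighted dilation by $t\in\C^*$, defined on a finite cover, multiplies the metric by $|t|^2$. So the Euler field $\xi$ is homothetic and $J\xi$ preserves the K\"ahler form. It follows that $\nabla\xi=\mathrm{id}$, and the metric is a cone.

The squared distance $v$ from the origin is thus a continuous plurisubharmonic potential. Its Monge--Amp\`ere measure does not charge analytic sets \cite{BT82}. Choose $q$ with all $q\Delta_l\in\Z$, and pull $v$ back by $z\mapsto(z_l^{q\Delta_l})$, a map of degree $\prod q\Delta_l$. We get a function $\tilde v$ with $\tilde v(tz)=|t|^{2q}\tilde v(z)$. The mass of $(dd^c\tilde v)^N$ on $\{\tilde v<1\}$ is the mass of $(dd^c\log\tilde v)^N$ at $0$. By Demailly's comparison theorem \cite[Ch.~III, \S7]{De}, adding a bounded function to $\log\tilde v$ does not change this mass. So it is $q^N$ times the mass for $|z|^2$, which gives the volume.
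\end{proof}

We denote the product distance on $\Co$ by $\dd_\Co$.

\section{Adapted Coordinates}\label{sec:coord}
\subsection{Power sums of clusters}
We fix an atlas. At each singular point we use the chart of Section \ref{ssec:clusters} for $|x|<2R$. Here $R$ is so small that these charts are disjoint and $|\eta_i-\eta_l|\geq C^{-1}|x|^{\val(\eta_i-\eta_l)}$ whenever $\eta_i\neq\eta_l$. We add finitely many \emph{smooth charts}. These are Darboux charts over $|x|<2$ in which $\Sigma_\red=\{y=0\}$ and
\[ f_b=y^{m_i}+\sum_kp_k(b;x)\,y^{m_i-k}.\]
We require that the half-size charts $\{|x|<R\}$ and $\{|x|<1\}$ cover $\Sigma_\red$. For a leaf, $(\log x,h)$ are also Darboux coordinates in which the branch is $\{h=0\}$. Any two such coordinate systems are related by
\begin{equation}\label{equ:transition}
x'=\phi(x)+O(y),\qquad y'=y/\phi'(x)+O(y^2).
\end{equation}

For $b$ near $o$ and $|x|$ near $R$, each cluster $c$ determines a group of $m_c$ roots of $G_b(x,\cdot)$. Subtracting $\varphi_c$ from them gives a point $h^c(b;x)\in\Sym^{m_c}\C$. Its power sums $s_{c,k}(b;x)$ are holomorphic in $b$ and $x^{1/e_c}$. We define holomorphic functions $F_{c,j,k}$ near $o$ by the Laurent expansion
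\[ s_{c,k}(b;x)-s_{c,k}(o;x)=\sum_jF_{c,j,k}(b)\,x^j,\qquad1\leq k\leq m_c .\]
Note that $s_{c,k}(o;x)$ has no constant term.

\begin{lemm}\label{lemm:cycle}
The tuple $(e_cF_{c,0,1}(b))$, indexed by the edges, is a $1$-cycle on $\Gamma$.
\end{lemm}
\begin{proof}
The constant term of the sum of the roots in a group is additive, and it vanishes for a root cluster. This gives the cycle condition at the inner clusters. At the vertex $\Sigma_i$, let $b\in B^\reg$. Consider the part of $\Sigma_b$ which lies near $\Sigma_i$ and outside the charts $\{|x|<R\}$. The integral of $\alpha$ over its boundary is $\pm2\pi i\sum_ze_z\dot F_{z,0,1}$, and it vanishes by Stokes' theorem. So $\sum_ze_zF_{z,0,1}$ is constant, hence zero.
\end{proof}

We now select $N$ functions $F_l$ on $B$, together with homogeneous coordinates $U_l$ on $\Co$ of weights $\Delta_l$.
\begin{itemize}
\item[i)] For $\Fl$ we take $F_{c,0,1}$ for the edges outside a spanning tree. We also take $F_{c,0,k}$ for $2\leq k\leq\kappa_c$, using only one of any two paired edges. The coordinate $U_l$ is the corresponding power sum of $\mu_c$. We call these the \emph{neck coordinates}.
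\item[ii)] On $\A_c$, consider for $j>0$ the coefficient of $x^j$ in the difference of the $k$-th power sums of $Q$ and $Q_c$. It is a homogeneous polynomial of weight $k-j/r_c$. The differentials of these polynomials span the cotangent space at $Q_c$, and we choose a basis among them. Since the weights are positive, the chosen polynomials $U_l$ are global coordinates. We take the corresponding $F_{c,j,k}$.
\item[iii)] On each summand of $\Hi_i$, we choose linear coordinates $U_l$ given by evaluation at points $x_l$ of the half-size smooth charts. We take $F_l=p_k(b;x_l)$.
\end{itemize}

\subsection{The differential}
\begin{theo}\label{theo:coord}
The functions $F_1,\dots,F_N$ are holomorphic coordinates on $B$ centred at $o$.
\end{theo}
\begin{proof}
By Proposition \ref{prop:dim}, there are $N$ of them. Suppose that they all have zero derivative along some $\dot b\neq0$ in $T_oB$. For each cluster $c$, write
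\[ \dot G(x,\varphi_c+h)=\gamma_cx^{J_c}h^{m_c}\sum_{j}\sum_{k\leq m_c}a^c_{jk}\,x^jh^{-k}.\]
Let the \emph{$r$-weight} of $x^jh^{-k}$ be $k-j/r$. Let $\Delta_c(r)$ be the largest $r$-weight of a term with $a^c_{jk}\neq0$. For a child $c'$ of $c$ we have $\Delta_{c'}(r_c)=\Delta_c(r_c)$, because $\val(\varphi_{c'}-\varphi_c)\geq r_c$ and $J_{c'}=J_c+r_c(m_c-m_{c'})$. For a leaf, $\Delta_c(\infty)$ is the order of the pole of $\dot f/f$ along the branch.

Let $\Delta$ be the maximum of the $\Delta_c(r_c)$ over all inner clusters and of the pole orders of $\dot f/f$ along all $\Sigma_i$. By assumption i), $\Delta\geq1$. If $c$ is not a root cluster, every term $a^c_{jk}x^jh^{-k}$ has weight at most $\Delta$ for both $r=r_c^-$ and $r=r_c$. Therefore a term of $r$-weight exactly $\Delta$ satisfies
\begin{equation}\label{equ:signs}
j\leq0\ \text{ if }r=r_c^-,\qquad j=0\ \text{ if }r_c^-<r<r_c,\qquad j\geq0\ \text{ if }r=r_c .
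\end{equation}

Taking the logarithm of $G_b$ shows that $-\frac1k\dot F_{c,j,k}$ is the coefficient of $x^jh^{-k}$ in
\begin{equation}\label{equ:expansion}
\frac{\dot G}{G_o}=\Big(\sum a^c_{jk}x^jh^{-k}\Big)\cdot\frac{h^{m_c}}{P_c}\cdot\frac1{V_c}.
\end{equation}
Here the second factor is expanded in $h^{-1}$ and the third in $h$. For $r>r_c^-$, the third factor is $1$ plus terms of negative $r$-weight. For $r<r_c$, the same is true of the second. For inner $c$ and $r=r_c$, the second factor is $h^{m_c}/Q_c$ plus terms of negative weight.

\emph{Step 1: $a^c_{0,\Delta}=0$ for every edge $c$.} We may assume that $\Delta$ is an integer and $\Delta\leq m_c$. By \eqref{equ:signs} and \eqref{equ:expansion}, $\dot F_{c,0,\Delta}=-\Delta a^c_{0,\Delta}$. For $\Delta=1$, this vanishes by Lemma \ref{lemm:cycle}. For $\Delta>\kappa_c$, we use Lemma \ref{lemm:holo}. In the other cases $F_{c,0,\Delta}$ is one of the $F_l$, unless $c$ is the omitted edge of a pair $c,c'$.

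In that case, let $u,v$ be linear equations of the two tangent lines. The part of $\dot f/f$ of $2$-weight $\Delta$ is a homogeneous rational function of $(u,v)$ of degree $-2\Delta$, with poles only along $uv=0$. By \eqref{equ:signs}, both poles have order at most $\Delta$. So it is a constant times $(uv)^{-\Delta}$. Both $a^c_{0,\Delta}$ and $a^{c'}_{0,\Delta}$ are non-zero multiples of this constant. Since the second vanishes, so does the first.

\emph{Step 2: $\Delta_c(r_c)<\Delta$ for every inner cluster $c$.} Let $\dot Q=\sum a^c_{jk}x^jh^{m_c-k}$, summed over $k-j/r_c=\Delta$. All its terms have $j>0$. This follows from \eqref{equ:signs} and Step 1, or from $j\geq k$ if $c$ is a root cluster. With Lemma \ref{lemm:holo}, we obtain condition a). For a child $c'$,
\[ \dot Q(x,\theta_{c'}x^{r_c}+h)=\frac{\gamma_{c'}}{\gamma_c}\,x^{r_c(m_c-m_{c'})}\sum_{k-j/r_c=\Delta}a^{c'}_{jk}\,x^jh^{m_{c'}-k}.\]
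Only $j<0$ occurs on the right, by \eqref{equ:signs} and Step 1. This is condition b).

So $\dot Q$ is a tangent vector to $\A_c$ at the origin, of weight $\Delta$. By \eqref{equ:expansion}, $dU_l(\dot Q)=\dot F_l=0$ for the coordinates of weight $\Delta$. For the other coordinates, $dU_l(\dot Q)=0$ by homogeneity. Hence $\dot Q=0$.

\emph{Step 3: the pole along $\Sigma_i$ has order less than $\Delta$.} Assume that $\Delta\leq m_i$ is an integer. By \eqref{equ:transition}, the expressions $\dot p_\Delta\,dx^\Delta$ glue to a section of $K^\Delta$ on $\tilde\Sigma_i$ away from the points $z$. Near $z$ this section is $V_z(x,0)^{-1}\sum_ja^z_{j,\Delta}x^j(dx/x)^\Delta$. By \eqref{equ:signs}, Step 1 and Lemma \ref{lemm:holo}, it satisfies the pole conditions of $\Hi_i$. Its coordinates are $\dot F_l=0$, so it vanishes.

Steps 2 and 3 contradict the definition of $\Delta$.
\end{proof}

\section{Limits of Curves at All Scales}\label{sec:limits}
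We measure the distance of $\Sigma_b$ from $\Sigma$ by its \emph{deviation} $\dev(b)$. This is the maximum of two kinds of quantities. The first is the distance between the roots of $G_b(x,\cdot)$ and those of $G_o(x,\cdot)$, for $|x|\leq R$. The second is the norm of the roots of $f_b(x,\cdot)$ in the smooth charts, for $|x|\leq1$.

In this section $\eps$ is small and $\dev(b)\leq M\eps$ for a fixed $M$. Constants may depend on $M$. The exponent $\delta>0$ may decrease from line to line. We put $L=\log(1/\eps)$.

\subsection{Necks}
Fix $A$ large in terms of $M$. Put $x_c^-=A\eps^{1/r_c^-}$, with $x_c^-=0$ for a root cluster. Put $x_c^+=A\eps^{1/r_c}$, with $x_c^+=R$ for a leaf. For $x_c^-\leq|x|\leq R$, the elements of $c$ are more than $2M\eps$ away from the other roots of $G_o$. So $h^c(b;x)$ extends holomorphically to this annulus.

The \emph{neck} of $c$ is the annulus $Y_c=\{x_c^-<|x|\leq x_c^+\}$ in the variable $x^{1/e_c}$. For each $x$ with $0<|x|\leq R$, the groups whose necks lie over $x$ partition the roots of $G_b(x,\cdot)$.

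On $Y_c$ we have $|h^c(b;x)|\leq C\eps$. Let $\mu_c(b)\in\Sym^{m_c}\C$ be the point with power sums $F_{c,0,k}(b)$. It is zero for a root cluster. The Cauchy estimates for the Laurent coefficients of $s_{c,k}$ on the boundary circles, and the H\"older continuity of roots, give
\begin{equation}\label{equ:neck}
\dist\big(h^c(b;x),\mu_c(b)\big)\leq C\eps\left(\Big(\frac{x_c^-}{|x|}\Big)^\delta+\Big(\frac{|x|}{x_c^+}\Big)^\delta\right)\qquad\text{on }Y_c .
\end{equation}

\begin{lemm}\label{lemm:relations}
\begin{itemize}
\item[i)] For $k>\kappa_c$, we have $\sigma_k(\mu_c(b))=O(\eps^{k+\delta})$.
\item[ii)] If $c,c'$ are paired, then $\sigma_k(\mu_{c'}(b))=(-1)^k\sigma_k(\mu_c(b))+O(\eps^{k+\delta})$.
\end{itemize}
\end{lemm}
\begin{proof}
Write $\mu_c(b)=(\mu_1,\dots,\mu_{m_c})$. For i), we may assume $\kappa_c<k\leq m_c$, so that $e_c=1$ and $\kappa_c=I_c$. Fix $r\in(r_c^-,r_c)$ and consider the torus $|x|=\eps^{1/r}$, $|h|=\eps$. On it, the roots outside the group $c$ are at distance at least $C^{-1}\eps^{r_c^-/r}$ from $\varphi_c$. With \eqref{equ:neck}, we get
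\[ G_b(x,\varphi_c+h)=\gamma_cx^{J_c}\Big(\prod_i(h-\mu_i)+O(\eps^{m_c+\delta})\Big).\]
By Lemma \ref{lemm:holo}, the monomial $x^{J_c}h^{m_c-k}$ does not occur on the left. Cauchy's formula gives i).

For ii), let $u=y-\lambda x$ and $v=y-\lambda'x$ define the tangent lines belonging to $c$ and $c'$. Put $w=uv/(\lambda-\lambda')$. Choose $r>2$ smaller than $r_c$, $r_{c'}$, $\val(\varphi_c-\lambda x^2)$ and $\val(\varphi_{c'}-\lambda'x^2)$. On the torus $|v|=\eps^{1/r}$, $|uv|=\eps$, the coordinate $x$ has size $\eps^{1/r}$ and $w=xu(1+O(\eps^\delta))$. By \eqref{equ:neck}, the factors $y-y_i$ of $f_b$ are $u(1-\mu_i/w+O(\eps^\delta))$ for the group $c$, and $v(1+O(\eps^\delta))$ for the group $c'$. So
\[ f_b=u^{m_c}v^{m_{c'}}\Big(\prod_i(1-\mu_i/w)+O(\eps^\delta)\Big).\]
On the torus $|u|=\eps^{1/r}$, $|uv|=\eps$, the same holds with $-\mu_{c'}(b)$ in place of $\mu_c(b)$. Now compute the Taylor coefficient of $u^{m_c-k}v^{m_{c'}-k}$ in $f_b$ on both tori.
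\end{proof}

Let $\hat\eps$ be either $\eps$ or $\eps/\sqrt L$. The errors in Lemma \ref{lemm:relations} are $o(\hat\eps^k)$. Together with Lemma \ref{lemm:cycle}, this gives the following.

\begin{coro}\label{coro:neck}
Suppose that $\eps\to0$ and that $\hat\eps^{-\Delta_l}F_l(b)$ converges for all neck coordinates. Let $(\mu_c)\in\Fl$ be the point whose coordinates are these limits. Then $\mu_c(b)/\hat\eps\to(\mu_c,0,\dots,0)$ for every edge $c$. \qed
\end{coro}

\subsection{Compactness}
\begin{prop}\label{prop:compact}
Consider a sequence with $\eps\to0$, $\dev(b)\leq M\eps$, and $F_l(b)=o(\eps^{\Delta_l})$ for the neck coordinates. After passing to a subsequence, the following hold.
\begin{itemize}
\item[i)] For each inner cluster, $\eps^{-1}h^c(b;\eps^{1/r_c}x)$ converges locally uniformly on $\C^*$ to the roots of some $Q\in\A_c$.
\item[ii)] Away from the singular points, the forms $\eps^{-1}y_l(b;x)\,dx$ converge locally uniformly to the roots of a point of $\Hi_i$.
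\item[iii)] The coordinates of these limits are $U_l=\lim\eps^{-\Delta_l}F_l(b)$.
\end{itemize}
\end{prop}
\begin{proof}
By Corollary \ref{coro:neck}, $\mu_c(b)=o(\eps)$ for all $c$. The functions in i) are bounded by $M+C|x|^{r_c}$. By Montel's theorem, a subsequence converges to the roots of a monic polynomial $Q(x,h)$. By \eqref{equ:neck} for $c$, these roots are $O(|x|^\delta)$ as $x\to0$. By \eqref{equ:neck} for a child $c'$, there are $m_{c'}$ of them of the form $\theta_{c'}x^{r_c}+O(|x|^{-\delta})$ as $x\to\infty$. So $Q-Q_c$ is a polynomial in $x^{1/e_c}$ and $h$ which satisfies b) and has only exponents $j>0$.

At this scale, the distance from $\varphi_c$ to the roots outside the group is much larger than $\eps$. Hence, with $x_\eps=\eps^{1/r_c}x$,
\[ \frac{G_b(x_\eps,\varphi_c+\eps h)}{\gamma_c\,x_\eps^{J_c}\,\eps^{m_c}}\longrightarrow Q(x,h).\]
Lemma \ref{lemm:holo} now gives the rest of condition a). This proves i).

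For ii), Montel's theorem applies in the half-size charts, and the limits glue by \eqref{equ:transition}. Near a leaf $z$, let $Q(x,h)$ be the limit polynomial. Its roots are $O(|x|^\delta)$ by \eqref{equ:neck}. Moreover, $G_b(x,\varphi_z+\eps h)/(\gamma_zx^{J_z}\eps^{m_z})$ converges to $V_z(x,0)Q$, and $V_z(x,0)$ is a unit. With Lemma \ref{lemm:holo}, this gives the pole conditions.

Finally, iii) holds because Laurent coefficients and values are continuous under locally uniform convergence. Here we use that $b=o$ has the limit $Q_c$ in i).
\end{proof}

\begin{prop}\label{prop:dev}
For $b$ near $o$, we have $\dev(b)\leq C\max_l|F_l(b)|^{1/\Delta_l}$.
\end{prop}
\begin{proof}
Otherwise there is a sequence $b\to o$ with $\eps=\dev(b)>0$ and $F_l(b)=o(\eps^{\Delta_l})$ for all $l$. By Proposition \ref{prop:compact}, all limits are the origins of the $\A_c$ and $\Hi_i$. So the roots in the smooth charts are $o(\eps)$ for $|x|\leq1$.

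Fix a large number $A'$. Call the parts of $Y_c$ where $|x|\leq A'x_c^-$ or $|x|\geq x_c^+/A'$ its \emph{ends}, and the rest its \emph{middle}. On the ends, Proposition \ref{prop:compact} gives $\dist(h^c(b;x),h^c(o;x))=o(\eps)$. On the middle, \eqref{equ:neck} bounds both $|h^c(b;x)|$ and $|h^c(o;x)|$ by $\eps(CA'^{-\delta}+o(1))$. Since the necks account for all roots, $\dev(b)\leq\eps(CA'^{-\delta}+o(1))$. For large $A'$ this contradicts $\dev(b)=\eps$.
\end{proof}

\section{Tangent Cones}\label{sec:cones}
\subsection{Convergence of the distances}
Put $\eps_l=\eps/\sqrt L$ for the neck coordinates and $\eps_l=\eps$ for the others. By Theorem \ref{theo:coord}, the equations
\[ F_l(b_\eps(U))=\eps_l^{\Delta_l}U_l,\qquad l=1,\dots,N,\]
define an open holomorphic embedding $b_\eps$ of any ball $D\subset\Co$ into $B$, once $\eps$ is small.

\begin{theo}\label{theo:main}
Let $(\Sigma_b)_{b\in B}$ be a family as in Section \ref{sec:prel}, and suppose that $\Sigma_o$ has no multiple rational component. Then
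\[ \eps^{-1}\dd\big(b_\eps(U),b_\eps(U')\big)\longrightarrow\dd_\Co(U,U')\]
locally uniformly on $\Co\times\Co$. For every $T$ there is a ball $D$ such that, for small $\eps$, the set $b_\eps(D)$ contains the $\dd$-ball of radius $T\eps$ about $o$. In particular, $(B,\eps^{-1}\dd,o)$ converges to $(\Co,\dd_\Co,0)$ in the pointed Gromov--Hausdorff sense.
\end{theo}
\begin{proof}
Fix a ball $D$. By Proposition \ref{prop:dev}, $\dev(b_\eps(U))\leq M\eps$ on $D$. The limits in Proposition \ref{prop:compact} are determined by their coordinates. So for each $U\in D$ they exist without passing to a subsequence, and they are the components of $U$ in $\A_c$ and $\Hi_i$. By Corollary \ref{coro:neck}, uniformly on $D$,
\begin{equation}\label{equ:mu}
\sqrt L\,\eps^{-1}\mu_c(b_\eps(U))\longrightarrow(\mu_c(U),0,\dots,0).
\end{equation}

Choose a partition of unity on $\Sigma_\red$ subordinate to the half-size charts. Let $\Phi$ be the family of Section \ref{ssec:metric}, formed with this partition and with the same large $A$ as the necks. We define an $L^2$-family $\Phi_\eps$ on $D$. On each neck $Y_c$, with measure $|dx/x|^2$, it is $\eps^{-1}h^c(b_\eps(U);x)$. On each smooth chart, with measure $|dx|^2$, it is given by the roots of $f_{b_\eps(U)}$ divided by $\eps$. On the smooth charts and on the necks of the leaves, we multiply the measure by the partition of unity.

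By \eqref{equ:transition}, the weights given to a point of $\Sigma_{b_\eps(U)}$ add up to $1+o(1)$, uniformly. So by \eqref{equ:area}, the pullback $\g_\eps$ of $\eps^{-2}$ times the special K\"ahler metric is $(1+o(1))$-comparable to $\Phi_\eps$. If $c$ is not a root cluster, $Y_c$ has area $(\ell_c+o(1))L$. Hence $\|\Phi_\eps\|$ is bounded, by \eqref{equ:neck} and \eqref{equ:mu}.

We claim that $\psi_\eps\to\psi$ and $\rho_\eps\to\rho$. Split each neck into its ends and its middle, as in the proof of Proposition \ref{prop:dev}. On the ends and on the smooth charts, $\Phi_\eps$ converges uniformly after rescaling $x$. The limit is the restriction of $\Phi$ to compact pieces. As $A'\to\infty$, these pieces exhaust the measure spaces belonging to the $\A_c$ and $\Hi_i$.

On the middle of $Y_c$, \eqref{equ:neck} shows that $\Phi_\eps(U)$ is within $L^2$-distance $CA'^{-\delta}$ of the constant $\eps^{-1}\mu_c(b_\eps(U))$. This constant is zero for a root cluster. For an edge, its contribution converges to that of the atom of mass $\ell_c$, by \eqref{equ:mu}. Letting $\eps\to0$ and then $A'\to\infty$ proves the claim. By Proposition \ref{prop:model}, $\Phi$ is tame. So Proposition \ref{prop:criterion} applies on every ball $D$.

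Let $K\ni0$ be compact. By Proposition \ref{prop:criterion} i), for any sufficiently large $T$, the diameters of $K$ for $\dd_\Co$ and of $b_\eps(K)$ for $\eps^{-1}\dd$ are less than $T$ when $\eps$ is small. Since $\rho$ is proper, there is a ball $D'\supset K$ with $\rho(K,\partial D')>T$. Take $D\Supset D'$. By Lemma \ref{lemm:holder} iii), for small $\eps$ every path which starts in $b_\eps(K)$ and leaves $b_\eps(D')$ is longer than $T\eps$. This proves the second assertion. It also shows that almost minimising paths between points of $K$ stay in $D'$, both for $\eps^{-1}\dd$ and for $\dd_\Co$. The first assertion now follows from Proposition \ref{prop:criterion}.
\end{proof}

\subsection{The Euclidean factor}
The coordinates of weight one belong to $\C^{b_1(\Gamma)}$ and to the summands $H^0(\tilde\Sigma_i,K)$ of the $\Hi_i$. The latter split off isometrically, by subtracting the mean of the roots. Hence
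\[ \Co=\C^{\,b_1(\Gamma)+\sum g_i}\times\Co',\]
where all weights of $\Co'$ are greater than one.

\begin{lemm}\label{lemm:split}
If $\Co$ is isometric to $\R\times\Co''$, the projection to $\R$ is an affine function on the factor $\C^{\,b_1(\Gamma)+\sum g_i}$.
\end{lemm}
\begin{proof}
Normalise the projection to vanish at the origin. It is affine along geodesics. On the smooth part it therefore has parallel gradient and is pluriharmonic. Being continuous, it is pluriharmonic on all of $\Co\cong\C^N$. It is homogeneous of degree one along rays, so it is the real part of a polynomial of weight one.
\end{proof}

\begin{coro}\label{coro:reduced}
Let $\Sigma$ be reduced, and let its Jacobian be an extension of an abelian variety of dimension $r_0$ by $(\C^*)^{r_1}\times\C^{r_2}$. Then $\Co=\C^{r_0+r_1}\times\Co'$, where $\Co'$ has dimension $r_2$ and no Euclidean factor. The tangent cone is Euclidean if and only if $\Sigma$ has at worst nodes.
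\end{coro}
\begin{proof}
We have $r_0=\sum g_i$, $r_1=b_1(\Gamma)$ and $r_0+r_1+r_2=N$. So the first statement follows from Lemma \ref{lemm:split}. A singular point with $k$ branches contributes $\delta_p-k+1$ to $r_2$. For a plane curve, this vanishes only at nodes.
\end{proof}

The $\GL(n,\C)$-Hitchin base is the isometric product of $H^0(X,K_X)$ and the $\SL(n,\C)$-Hitchin base. By Lemma \ref{lemm:split}, every tangent cone of the latter is $\C^{\,b_1(\Gamma)+\sum g_i-g}\times\Co'$.

\begin{coro}\label{coro:sl2}
The tangent cone of the $\SL(2,\C)$-Hitchin base at $q\neq0$ is the product of a Euclidean space and, for each zero of $q$ of order $\nu\geq3$, the cone
\[ \Big\{y^2=x^\nu+\sum_{0\leq i<\nu/2-1}u_ix^i\Big\},\qquad\text{where $u_i$ has weight }\frac{2(\nu-i)}{\nu+2}.\]
\end{coro}
\begin{proof}
At a zero of order $\nu\geq2$, choose $x$ such that the spectral curve is $y^2=x^\nu$. There is one inner cluster, with $m_c=2$ and $r_c=\frac\nu2+1$, and all edges have $\kappa=1$. Now put $y=h/x$ in Definition \ref{defi:AD}.
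\end{proof}

The non-Euclidean part has dimension $\sum(\lceil\nu/2\rceil-1)$, summed over the zeros of $q$. For an integral spectral curve, this is the number of additive Hecke parameters of the open stratum in \cite[Thm.~6.2]{Ho22}.

\subsection{The first degenerations}
\begin{exam}[Zeros of order 3, 4 and 5]
A zero of order $3$ has the single weight $\frac65$ and contributes the flat cone of angle $\frac{5\pi}3$. A zero of order $4$ has the weight $\frac43$ and contributes the angle $\frac{3\pi}2$, which is consistent with the bounds of \cite{WX}. A zero of order $5$ contributes a cone of complex dimension two, with weights $\frac{10}7,\frac87$ and volume ratio $\frac{49}{80}$.
\end{exam}

\begin{exam}[Two Puiseux pairs]
Let $\Sigma$ be integral with a single singular point, given in Darboux coordinates by $(y^2-x^3)^2=4x^5y$. Here $\delta=8$, and the roots are the conjugates of $\eta=x^{5/2}+x^{11/4}+\cdots$. The root cluster gives the curves
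\[ (y^2-x^3-v_1)(y^2-x^3-v_2)=0 ,\]
that is, the symmetric square of the flat cone of angle $\frac{5\pi}3$. The edge leaving it has $\kappa=2$ and gives $\C/\{\pm1\}$. The next cluster gives the curves
\[ h^2=t^{11}+u_5t^5+\dots+u_1t,\qquad t=x^{1/2}.\]
The tangent cone is the product of these three cones and $\C^{N-8}$. Its weights different from one are
\[ \tfrac65,\ \tfrac{12}5;\qquad2;\qquad\tfrac{12}{11},\ \tfrac{14}{11},\ \tfrac{16}{11},\ \tfrac{18}{11},\ \tfrac{20}{11}.\]
So a single unibranch singularity can contribute several factors.
\end{exam}

\begin{exam}[A non-reduced curve]
Let $n=4$ and $\Sigma=2\Sigma_1+2\Sigma_2$, where $\Sigma_1,\Sigma_2$ are graphs of holomorphic $1$-forms meeting transversally. There are $2g-2$ pairs of edges, all with $\kappa=2$. Each $\Hi_i$ is the rank two Hitchin base of $X$ with simple poles allowed for the quadratic differential at the $2g-2$ intersection points. The tangent cone is
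\[ \C^{2g-3}\times(\C/\{\pm1\})^{2g-2}\times\Hi_1\times\Hi_2 .\]
\end{exam}

\begin{thebibliography}{MSWW}

\bibitem[AD95]{AD95} P.~C. Argyres and M.~R. Douglas, \emph{New phenomena in $SU(3)$ supersymmetric gauge theory}, Nuclear Phys. B 448 (1995).

\bibitem[BT82]{BT82} E.~Bedford and B.~A. Taylor, \emph{A new capacity for plurisubharmonic functions}, Acta Math. 149 (1982).

\bibitem[CH17]{CH17} M.~Callies and A.~Haydys, \emph{Local models of isolated singularities for affine special K\"ahler structures in dimension two}, arXiv:1711.09118.

\bibitem[De]{De} J.-P. Demailly, \emph{Complex analytic and differential geometry}, online book.

\bibitem[DDMM]{DDMM} T.~Dokchitser, V.~Dokchitser, C.~Maistret and A.~Morgan, \emph{Arithmetic of hyperelliptic curves over local fields}, Math. Ann. 385 (2023).

\bibitem[DEL97]{DEL} R.~Donagi, L.~Ein and R.~Lazarsfeld, \emph{Nilpotent cones and sheaves on K3 surfaces}, Contemp. Math. 207 (1997).

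\bibitem[DS17]{DS17} S.~Donaldson and S.~Sun, \emph{Gromov--Hausdorff limits of K\"ahler manifolds and algebraic geometry, II}, J. Differential Geom. 107 (2017).

\bibitem[Fre20]{Fr20} L.~Fredrickson, \emph{Exponential decay for the asymptotic geometry of the Hitchin metric}, Comm. Math. Phys. 375 (2020).

\bibitem[Fr99]{Fr99} D.~S. Freed, \emph{Special K\"ahler manifolds}, Comm. Math. Phys. 203 (1999).

\bibitem[GST11]{GST} D.~Gaiotto, N.~Seiberg and Y.~Tachikawa, \emph{Comments on scaling limits of 4d $\mathcal N=2$ theories}, arXiv:1011.4568.

\bibitem[GTZ16]{GTZ} M.~Gross, V.~Tosatti and Y.~Zhang, \emph{Gromov--Hausdorff collapsing of Calabi--Yau manifolds}, arXiv:1304.1820.

\bibitem[Ha15]{Ha15} A.~Haydys, \emph{Isolated singularities of affine special K\"ahler metrics in two dimensions}, arXiv:1505.00462.

\bibitem[HHL25]{HHL} S.~He, J.~Horn and N.~Li, \emph{The asymptotics of the $\mathrm{SL}_2(\C)$-Hitchin metric on the singular locus: subintegrable systems}, preprint (2025).

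\bibitem[Hi87]{Hi87} N.~Hitchin, \emph{Stable bundles and integrable systems}, Duke Math. J. 54 (1987).

\bibitem[Hi99]{Hi99} N.~Hitchin, \emph{The moduli space of complex Lagrangian submanifolds}, Asian J. Math. 3 (1999).

\bibitem[Hi19]{Hi19} N.~Hitchin, \emph{Critical loci for Higgs bundles}, Comm. Math. Phys. 366 (2019).

\bibitem[Hi21]{Hi21} N.~Hitchin, \emph{Integrable systems and special K\"ahler metrics}, arXiv:1910.05170.

\bibitem[Ho22]{Ho22} J.~Horn, \emph{Semi-abelian spectral data for singular fibres of the $\SL(2,\C)$-Hitchin system}, Int. Math. Res. Not. (2022), arXiv:2003.07806.

\bibitem[HWX26]{HWX} Z.~Huang, S.~Wang and B.~Xu, \emph{Local models for special K\"ahler metric singularities along the discriminant locus of the $\mathrm{SL}_2(\C)$ Hitchin base}, arXiv:2601.03761.

\bibitem[KL77]{KL77} T.-C. Kuo and Y.-C. Lu, \emph{On analytic function germs of two complex variables}, Topology 16 (1977).

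\bibitem[Li21]{Li21} Y.~Li, \emph{On collapsing Calabi--Yau fibrations}, arXiv:1706.10250.

\bibitem[MSWW]{MSWW} R.~Mazzeo, J.~Swoboda, H.~Weiss and F.~Witt, \emph{Asymptotic geometry of the Hitchin metric}, arXiv:1709.03433.

\bibitem[TZ20]{TZ20} V.~Tosatti and Y.~Zhang, \emph{Collapsing hyperk\"ahler manifolds}, arXiv:1705.03299.

\bibitem[WX26]{WX} S.~Wang and B.~Xu, \emph{Uniform singular models for the special K\"ahler metric near a quadratic differential with a quadruple zero}, arXiv:2612.18855.

\bibitem[Xie13]{Xie13} D.~Xie, \emph{General Argyres--Douglas theory}, arXiv:1204.2270.

\end{thebibliography}

\end{document}
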